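\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\proof}{\noindent{\sc Proof.} \quad}
\newcommand{\qed}{\hfill$\Box$ \vskip.2cm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Om}{\Omega}
\newcommand{\pO}{\partial\Omega}
\newcommand{\bom}{\overline{\Omega}}
\newcommand{\io}{\int_\Omega}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\sig}{\sigma}
\newcommand{\lam}{\lambda}
\newcommand{\tm}{T_{max}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
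\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\allowdisplaybreaks

\begin{document}
\title{Well-posedness for compressible viscous flow\\ with discontinuous density:\\
A first-order approach covering nonlinear pressure laws\\ and no-slip boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We consider the barotropic compressible Navier-Stokes system
\[
 \rho_t+\dv(\rho u)=0,\qquad
 (\rho u)_t+\dv(\rho u\otimes u)+\na P(\rho)=\dv\big(\mu(\na u+\na u^T)\big)+\na(\lam\dv u)
\]
with densities that are bounded but may be discontinuous.
Solutions of this kind have been known since the work of Hoff in the 1990s. Their uniqueness for nonlinear $P$
appears to have remained open, as does their global existence in bounded domains with no-slip boundary.

We prove uniqueness among all weak solutions with bounded density and exponentially integrable velocity gradient,
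for arbitrary locally Lipschitz $P$, with vacuum and density-dependent viscosities allowed.
This covers Hoff's solutions with initial velocity in $H^s$, $s>\frac n2-1$.
In smoothly bounded domains with no-slip boundary we then construct a unique global, exponentially decaying solution
for small data whose density satisfies a H\"older condition at boundary points and is merely measurable in the interior.
\end{abstract}

\section{Introduction}
Jumps in the density of a viscous gas are carried along by the flow, and viscosity does not smooth them.
Their standard description is the problem
\begin{equation}\label{0}
 \left\{\begin{array}{ll}
 \rho_t+\dv(\rho u)=0, & x\in\Om,\ t>0,\\[1mm]
 (\rho u)_t+\dv(\rho u\otimes u)=\dv S(\rho,\na u),\quad & x\in\Om,\ t>0,\\[1mm]
 u=0, & x\in\pO,\ t>0,\\[1mm]
 \rho(x,0)=\rho_0(x),\quad (\rho u)(x,0)=j_0(x), & x\in\Om,
 \end{array}\right.
\end{equation}
for the density $\rho$ and the velocity $u$, where $(\na u)_{kl}=\partial_l u_k$ and
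\[
 S(\rho,M):=\mu(\rho)(M+M^T)+\big(\lam(\rho)\tr M-P(\rho)\big)I .
\]
Throughout, $n\ge2$, and $\Om$ is $\R^n$, the torus $\T^n$, or a domain in $\R^n$ with Lipschitz boundary. We assume that
\begin{equation}\label{A}
 \mu,\lam,P \mbox{ are locally Lipschitz on } [0,\infty),\qquad \mu>0,\qquad 2\mu+n\lam\ge0 .
\end{equation}

Near equilibrium, (\ref{0}) has unique global solutions in bounded domains if the density lies in a space
of continuous functions (\cite{MN}, \cite{DT}). For large data there are global finite-energy solutions
(\cite{Lions}, \cite{FNP}), but these are not known to be unique or to have bounded density.
An intermediate theory was initiated by Hoff, who constructed global small-energy solutions in $\R^2$ and $\R^3$
with $\rho$ merely in $L^\infty$ (\cite{H95}, \cite{H02}, \cite{HS}).
On the torus, solutions with bounded density and vacuum were obtained locally in time in \cite{Des},
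and globally for large bulk viscosity in \cite{DM}.

Two basic questions are left open by this theory. The first is uniqueness. For a general bounded density,
the available estimates place $\na u$ in $BMO$ but not in $L^\infty$.
The results in \cite{H06}, \cite{Ger} and \cite{DFP} require a Lipschitz bound for the velocity, which in \cite{DFP} is derived
from tangential regularity of $\rho_0$. Danchin and Mucha (\cite{DM}) dispense with this bound,
but only when $P$ is linear. This excludes the isentropic law $P(\rho)=\rho^\gamma$ with $\gamma>1$.

The second question concerns solid walls. The density bound rests on an elliptic equation for the effective
viscous flux, and the no-slip condition supplies no boundary condition for this flux.
Slip conditions have been treated in \cite{H05}, and the no-slip condition in a half-space by Perepelitsa (\cite{Per}).
We know of no corresponding result for bounded domains with no-slip boundary.

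\medskip\noindent
{\bf Objectives and main results.} \quad
This paper addresses both questions. Let $T\in(0,\infty)$, $0\le\rho_0\in L^\infty(\Om)$ and $j_0\in\mathcal D'(\Om;\R^n)$.
By a {\em weak solution} of (\ref{0}) in $\Om\times(0,T)$ we mean a pair with
$0\le\rho\in L^\infty(\Om\times(0,T))$ and $u\in L^2((0,T);W_0^{1,2}(\Om;\R^n))$ such that
\begin{align}
 \int_0^T\!\!\io\rho(\vp_t+u\cdot\na\vp)+\io\rho_0\vp(\cdot,0)&=0,\label{w1}\\
 \int_0^T\!\!\io\rho u\cdot\big(\vp_t+(u\cdot\na)\vp\big)+\langle j_0,\vp(\cdot,0)\rangle
 &=\int_0^T\!\!\io S(\rho,\na u):\na\vp\label{w2}
\end{align}
for all scalar, respectively vector-valued, $\vp\in C_0^\infty(\Om\times[0,T))$.
Exponential integrability will be measured by
\[
 \|f\|_Y:=\sup_{p\ge2}\frac1p\|f\|_{L^p} .
\]

\begin{theo}\label{T1}
 Assume (\ref{A}), and let $\rho_0\not\equiv0$. Then (\ref{0}) has at most one weak solution in $\Om\times(0,T)$ such that
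 \begin{equation}\label{cl}
  \int_0^T t^\beta\|\na u(\cdot,t)\|_Y^2\,dt<\infty\qquad\mbox{for some }\beta\in[0,1).
 \end{equation}
\end{theo}

The existence theories above provide bounds for the inertial force, and these imply (\ref{cl}):

\begin{cor}\label{C2}
 Assume (\ref{A}), let $\rho_0\not\equiv0$, and suppose that either

 i) $\Om\in\{\R^n,\T^n\}$, $\mu$ is constant and $q\in(n,\infty)$, or

 ii) $\Om$ is $\T^n$ or a smoothly bounded domain, $\mu$ and $\lam$ are constant and $q=n$.

 \noindent Then (\ref{0}) has at most one weak solution for which $f:=(\rho u)_t+\dv(\rho u\otimes u)$ satisfies
 \begin{equation}\label{fq}
  \int_0^T t^\beta\|f(\cdot,t)\|_{L^q(\Om)}^2\,dt<\infty\qquad\mbox{for some }\beta\in[0,1).
 \end{equation}
\end{cor}

\noindent{\bf Remark.} \quad
i) \ For $n\in\{2,3\}$, Hoff's estimates for $\dot u=u_t+(u\cdot\na)u$ read
\begin{equation}\label{hoff}
 \int_0^T\Big\{t^{1-s}\|\sqrt\rho\,\dot u\|_{L^2(\Om)}^2+t^{2-s}\|\dot u\|_{W^{1,2}(\Om)}^2\Big\}dt<\infty .
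\end{equation}
If $s\in(\frac n2-1,1]$, we can choose $q\in(n,6)$ with $\kappa:=\frac32-\frac3q<s$. Since $f=\rho\dot u$ and
$\|\rho\dot u\|_{L^q}\le C\|\sqrt\rho\,\dot u\|_{L^2}^{1-\kappa}\|\dot u\|_{W^{1,2}}^\kappa$, (\ref{hoff}) implies (\ref{fq}) with
$\beta=1-s+\kappa$. Hence, under (\ref{A}), the solutions with initial velocity in $H^s$ from \cite{H02} and \cite{HS}
are unique in their class, and so are those from \cite{DM}, where $s=1$.
Part ii) of the corollary applies to the planar solutions from \cite{Des}. Part i) also admits the
laws $\lam(\rho)=\rho^b$, $b\ge1$, of Vaigant-Kazhikhov type (\cite{VK}).

ii) \ We make no claim at the endpoint $s=\frac n2-1$, and we do not compare with finite-energy solutions
that violate (\ref{cl}).

\medskip
Our second main result is a global well-posedness statement in the presence of walls. We write $d(x):={\rm dist}(x,\pO)$.

\begin{theo}\label{T3}
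 Let $\Om\subset\R^n$ be a bounded domain with smooth boundary. Assume (\ref{A}) with constant $\mu$ and $\lam$, and with
 $P\in C^\infty((0,\infty))$ such that $P'(1)>0$. Let $q\in(n,\infty)$ and $\theta:=1-\frac nq$.
 Then there exist $\eta>0$, $\omega>0$ and $\Gamma>0$ with the following property. Suppose that $u_0\in W_0^{1,q}(\Om;\R^n)$, that
 $\rho_0=1+\vp_0+d^\theta\psi_0$ with $\io\rho_0=|\Om|$, and that
 \begin{equation}\label{small}
  \|u_0\|_{W^{1,q}(\Om)}+\|\vp_0\|_{C^\theta(\bom)}+\|\psi_0\|_{L^\infty(\Om)}\le\eta .
 \end{equation}
 Then (\ref{0}) with $j_0=\rho_0u_0$ has exactly one global weak solution which satisfies (\ref{cl}) for all $T>0$, and
 \begin{equation}\label{dec}
  \|\rho(\cdot,t)-1\|_{L^\infty(\Om)}+\|u(\cdot,t)\|_{L^\infty(\Om)}\le\Gamma e^{-\omega t}\qquad\mbox{for a.e.~}t>0 .
 \end{equation}
\end{theo}

\noindent{\bf Remark.} \quad
An admissible example is $\rho_0=1+\eps({\bf 1}_D-|D|/|\Om|)$ with any measurable $D\Subset\Om$ and small $\eps$.
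Discontinuities may also accumulate at $\pO$. A H\"older condition at boundary points goes back to \cite{Per};
we do not decide whether it can be dropped.

\medskip\noindent
{\bf Main ideas.} \quad
In material coordinates, (\ref{0}) is a viscous wave equation for the flow map. For a small irrotational displacement $\xi$
and constant viscosities, it linearizes to
\[
 \xi_{tt}=\nu\Delta\xi_t+P'(1)\Delta\xi,\qquad\nu:=2\mu+\lam,
\]
and the density is a function of $\na\xi$. A theory without derivatives of $\rho$ is thus a theory for a viscous wave
equation without second derivatives of $\xi$. For scalar equations of Kuznetsov and Westervelt type, such a theory was recently
developed by Boudjeriou and Winkler (\cite{BW}). They use $v=\xi_t+a\xi$ to split the equation into a parabolic equation
and a damped ODE. They add a weighted first-order norm of the non-diffusing component to a parabolic energy,
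and close the resulting conditional estimates by a continuity argument. Our proof of Theorem \ref{T3} adapts this splitting and the continuity argument to (\ref{0}).

For Theorem \ref{T1} we estimate the difference $\xi=X_1-X_2$ of two flow maps. Material coordinates were already used
for uniqueness in \cite{H06} and \cite{DFP}, but here $\na X_i$ may be unbounded, so that the equation
in these coordinates is not uniformly parabolic. We therefore use only the relative deformation
$A=\na X_2(\na X_1)^{-1}$ and the functional
\[
 \F(t)=\frac12\io\rho_0|\xi_t|^2+\Lambda t^{-\beta'}\io\big(|A-I|^2+|\cof A-I|^2\big)\det\na X_1 .
\]
All error terms turn out to be quadratic in $(A-I,\cof A-I)$, with coefficients of size $|\na u_i|^2$.
Yudovich's $L^p$ argument (\cite{Yud}) replaces these coefficients by $\Lambda^2$ at the price of an error $e^{-\Lambda}$.
By itself this is one power of $\Lambda$ too many. The large weight in $\F$ absorbs one power, leaving
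\[
 \F'(t)\le\Lambda\phi(t)\big(\F(t)+\Lambda e^{-\Lambda}\big)\qquad\mbox{with }\phi\in L^1 ,
\]
and uniqueness follows as $\Lambda\to\infty$ (Sections \ref{s3} and \ref{s4}).

For Theorem \ref{T3}, the counterpart of $\xi_t+a\xi$ is the effective velocity $v=u-\cG\sig$, where $\sig=P(\rho)-P(1)$ and
$\cG\sig$ solves a Lam\'e system. This variable is known from \cite{H02}, \cite{Has} and, in bounded domains, \cite{SWZ}.
It solves a parabolic equation, while
\[
 \sig_t+u\cdot\na\sig+a\sig=-ah+\dots,\qquad a:=P'(1)/\nu .
\]
The harmonic function $h$ is generated by the wall, and it is neither small nor of lower order.
We show that $h$ obeys a second damped ODE, this time in $C^\theta(\bom)$, in which the transport term causes no loss
of derivatives. Together with a linearly damped energy, this closes the loop (Sections \ref{s5}--\ref{s7}).

\section{Some functional inequalities}
We begin with the exponential integrability encoded in $\|\cdot\|_Y$.

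\begin{lem}\label{L21}
 Let $\kappa>0$ and $m\ge0$ be such that $\|m\|_Y\le\frac1{2e\kappa}$. Then $\int(e^{\kappa m}-1-\kappa m)\le\frac12$.
 If $\kappa\ge1$, then also $\int_{\{m>1\}}e^{\kappa m}\le2$.
\end{lem}
\proof
 Since $p^p\le e^pp!$, the first integral equals $\sum_{p\ge2}\frac{\kappa^p}{p!}\|m\|_{L^p}^p\le\sum_{p\ge2}2^{-p}$.
 The second claim follows from
 \begin{equation}\label{e4}
  e^s\le4(e^s-1-s)\qquad\mbox{for all } s\ge1 .
 \end{equation}
\qed

In the rest of this section, $\Om$ is smoothly bounded, $\mu$ and $\lam$ are constant, $q>n$ and $\theta=1-\frac nq$.
By (\ref{A}), $\mu+\lam\ge0$. We let $\cL:=\mu\Delta+(\mu+\lam)\na\dv$, and denote by $\cG\sig$ the solution
$G\in W_0^{1,2}(\Om;\R^n)$ of $\cL G=\na\sig$. Standard elliptic theory gives
\begin{equation}\label{ell}
 \|\cG\sig\|_{W^{1,q}}\le C\|\sig\|_{L^q},\qquad
 \|\cG\sig\|_{W^{2,q}}\le C\|\na\sig\|_{L^q},\qquad
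 \|\cG\dv w\|_{L^q}\le C\|w\|_{L^q}
\end{equation}
for $w\in W_0^{1,q}(\Om;\R^n)$; the last estimate is dual to $W^{2,q'}$ regularity for $\cL$.
Moreover, $\|\na\cG\sig\|_{BMO}\le C\|\sig\|_{L^\infty}$ (\cite{Acq}; see also \cite{SWZ}), so that by the John-Nirenberg inequality,
\begin{equation}\label{bmo}
 \|\na\cG\sig\|_Y\le C\|\sig\|_{L^\infty}.
\end{equation}
We introduce the operators
\[
 \cK\sig:=\nu\dv\cG\sig\qquad\mbox{and}\qquad\cH\sig:=\cK\sig-\sig ,
\]
and note that $\cK1=0$ and $\io\cK\sig=0$. The next lemma controls $\cH$ by means of the norm
\[
 \|\sig\|_\star:=\|\sig\|_{L^\infty(\Om)}+\sup_{x\in\Om,\,y\in\pO}\frac{|\sig(x)-\sig(y)|}{|x-y|^\theta},\qquad\sig\in C^0(\bom),
\]
which is submultiplicative and requires no interior regularity.

\begin{lem}\label{L22}
 There exists $C>0$ such that for all $\sig\in C^\theta(\bom)$,
 \begin{equation}\label{H1}
  \|\cH\sig\|_{C^\theta(\bom)}+\|\cG\sig/d\|_{L^\infty}\le C\|\sig\|_\star ,
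 \end{equation}
 and such that whenever $\sig\in W^{1,q}(\Om)$ and $w\in W^{1,\infty}(\Om;\R^n)$ with $w=0$ on $\pO$,
 \begin{equation}\label{H2}
  \|\cH(w\cdot\na\sig)\|_{C^\theta(\bom)}\le C\big(\|w/d\|_{L^\infty}+\|\dv w\|_{L^\infty}\big)\|\sig\|_\star .
 \end{equation}
\end{lem}
\proof
 The Dirichlet Green matrix $\Phi$ of $-\cL$ satisfies
 $|\na_x^k\na_y^l\Phi(x,y)|\le C_{kl}|x-y|^{2-n-k-l}$ for $k+l\ge1$ (\cite{Sol}), and $\cG$ has the kernel $\dv_y\Phi$.
 We write $\Phi=\Phi_0+\Phi_b$, where $\Phi_0$ is the fundamental solution. The part of $\cG\sig$ due to $\Phi_0$ is
 $\nu^{-1}\na\Delta^{-1}(\sig{\bf 1}_\Om)$. Therefore $\cH$ has the smooth kernel $H:=\nu\dv_x\dv_y\Phi_b$.
 It is harmonic in $x$, because $\cL_x\Phi_b=0$, and it agrees with $\nu\dv_x\dv_y\Phi$ for $x\ne y$.
 With $\ell:=|x-y|+d(x)$, this implies that
 \begin{equation}\label{ker}
  |\na_xH(x,y)|\le c_1\ell^{-n-1}\qquad\mbox{and}\qquad|\na_y\na_xH(x,y)|\le c_1\ell^{-n-2}.
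 \end{equation}
 Indeed, for $|x-y|\ge\frac14d(x)$ this follows from the bounds for $\Phi$, and otherwise from these bounds and
 the maximum principle in $B_{d(x)/2}(x)$.

 Given $x\in\Om$, we choose $x^*\in\pO$ with $|x-x^*|=d(x)$. Then $|\sig(y)-\sig(x^*)|\le\|\sig\|_\star\ell^\theta$ and
 $d(y)\le\ell$ for all $y\in\Om$. Since $\cH1$ is constant and $w=0$ on $\pO$, we have
 \begin{align*}
  \na\cH\sig(x)&=\io\na_xH(x,y)\big(\sig(y)-\sig(x^*)\big)dy,\\
  \partial_k\cH(w\cdot\na\sig)(x)&=-\io\dv_y\big(w(y)\partial_{x_k}H(x,y)\big)\big(\sig(y)-\sig(x^*)\big)dy .
 \end{align*}
 By (\ref{ker}) and $\io\ell^{-n-1+\theta}dy\le c_2d(x)^{\theta-1}$, these expressions are bounded by $d(x)^{\theta-1}$ times
 the right-hand sides of (\ref{H1}) and (\ref{H2}), respectively. A gradient bound of this form controls the $C^\theta$ seminorm.
 The mean values are controlled by $\io\cH\sig=-\io\sig$ and $\io\cH(w\cdot\na\sig)=\io\sig\dv w$.

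 Finally, $\dv_y\Phi(x^*,y)=0$, so that $|\dv_y\Phi(x,y)|\le c_3d(x)|x-y|^{-n}$ if $|x-y|\ge2d(x)$. As $\cG1=0$, we obtain
 \[
  |\cG\sig(x)|\le c_4\|\sig\|_\star\bigg\{\int_{B_{2d(x)}(x)}|x-y|^{1-n}dy+d(x)\io|x-y|^{\theta-n}dy\bigg\}\le c_5\|\sig\|_\star d(x).
 \]
\qed

In particular, $\cK$ is bounded on the space $C^\theta_\#$ of functions in $C^\theta(\bom)$ with zero mean.
Its spectrum is related to the Cosserat spectrum of elasticity (\cite{Mik}). We need only the following.

\begin{lem}\label{L23}
 There exist $C>0$ and $\omega_1>0$ such that $\|e^{-t\cK}\sig\|_{C^\theta}\le Ce^{-\omega_1t}\|\sig\|_{C^\theta}$ for all
 $\sig\in C^\theta_\#$ and $t\ge0$.
\end{lem}
\proof
 As $\cK$ is bounded, it suffices to show that $z+\cK$ is bijective on the complexification of $C^\theta_\#$ whenever ${\rm Re}\,z\ge0$.
 With $G:=\cG\sig$ we have
 \[
  \io\overline\sig\,\cK\sig=\nu\io\big\{\mu|\na G|^2+(\mu+\lam)|\dv G|^2\big\}.
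 \]
 Thus $(z+\cK)\sig=0$ forces $G=0$, hence $\na\sig=0$ and $\sig=0$.

 Now let $g\in C^\theta_\#$. If $z\ne0$, then ${\rm Re}\,\frac\nu z\ge0$, so that the system $\cL G+\frac\nu z\na\dv G=\frac1z\na g$
 is strongly elliptic. By the Lax-Milgram lemma and Schauder theory for systems in divergence form, it has a solution
 $G\in C^{1+\theta}(\bom)$ vanishing on $\pO$. Then $\sig:=\frac1z(g-\nu\dv G)\in C^\theta_\#$ satisfies $G=\cG\sig$ and $(z+\cK)\sig=g$.
 If $z=0$, we use that the Stokes problem $\mu\Delta G=\na\pi$, $\nu\dv G=g$, $G|_{\pO}=0$ has a solution with
 $G\in C^{1+\theta}(\bom)$ and $\pi\in C^\theta_\#$ (\cite{GM}), and we take $\sig:=\pi+(\mu+\lam)\dv G$.
\qed

\section{A viscous wave equation for the flow maps}\label{s3}
In this section and the next, $(\rho_i,u_i)$, $i\in\{1,2\}$, are two weak solutions with the same data that satisfy (\ref{cl}),
without loss of generality with the same $\beta$. We fix $R$ such that $\rho_i\le R$. Constants may depend on both solutions.
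We extend $u_i$ by zero outside $\Om$, and integrals without a specified domain are taken over $\R^n$ or $\T^n$. Let
\[
 \alpha(t):=1+\|\na u_1(\cdot,t)\|_Y+\|\na u_2(\cdot,t)\|_Y\qquad\mbox{and}\qquad\delta(t):=\int_0^t\alpha(s)\,ds .
\]
By (\ref{cl}) and the Cauchy-Schwarz inequality, $\delta(t)\le Ct^{(1-\beta)/2}$. We fix $\tau\in(0,\min\{1,T\})$ such that
\begin{equation}\label{kap}
 \kappa(t):=\frac1{6e^{n+1}\delta(t)}\ge13n\qquad\mbox{for all }t\in(0,\tau].
\end{equation}
Morrey's inequality shows that $\|u_i\|_{L^\infty}\le C(\|u_i\|_{L^2}+\alpha)$, and that
$|u_i(x,t)-u_i(y,t)|\le Cp\,\alpha(t)|x-y|^{1-n/p}$ with $C$ independent of $p\ge2n$. Hence $u_i$ is log-Lipschitz with a constant
integrable in time. By Osgood's criterion it generates a unique flow of homeomorphisms $X_i(\cdot,t)$, and these fix
each point outside $\Om$. We put
\[
 U_i:=u_i\circ X_i,\qquad L_i:=(\na u_i)\circ X_i,\qquad m_i(\cdot,t):=\int_0^t|L_i(\cdot,s)|\,ds .
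\]
Sobolev regularity of such flows is known (see \cite{ANS}). We derive the quantitative form needed below.

\begin{lem}\label{L31}
 For $t\in[0,\tau]$, preimages of null sets under $X_i(\cdot,t)$ are null, and
 \begin{equation}\label{cY}
  \|f\circ X_i(\cdot,t)\|_Y\le3e^n\|f\|_Y
 \end{equation}
 for all measurable $f$. The gradient $F_i:=\na X_i$ belongs to $L^2_{loc}$ and solves $\partial_tF_i=L_iF_i$, $F_i(\cdot,0)=I$,
 for a.e.~$x$. With $J_i:=\det F_i$ we have
 \begin{equation}\label{cv}
  \int(f\circ X_i)J_i=\int f\quad\mbox{for all measurable } f\ge0,\qquad\mbox{and}\qquad\na U_i=L_iF_i .
 \end{equation}
 Moreover, in the operator norm, $|F_i^{\pm1}|\le e^{m_i}$, and $J_i^{\pm1}\le e^{nm_i}$.
\end{lem}
\proof
 We drop the index $i$. Let $u^\eps$ be a spatial mollification of $u$, and let $X^\eps,L^\eps,m^\eps,F^\eps,J^\eps$ be the associated objects.
 For these, all claims except (\ref{cY}) are classical. The function $I_\eps(t):=\int(e^{nm^\eps}-1-nm^\eps)$ is continuous with $I_\eps(0)=0$.
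 As long as $I_\eps\le1$, (\ref{e4}) gives $\int_{\{m^\eps>1\}}(J^\eps)^{-1}\le4$, and hence
 \begin{align*}
  \int|f\circ X^\eps|^p
  &\le e^n\int|f\circ X^\eps|^pJ^\eps+\Big(\int|f\circ X^\eps|^{2p}J^\eps\Big)^\frac12\Big(\int_{\{m^\eps>1\}}(J^\eps)^{-1}\Big)^\frac12\\
  &\le e^n\|f\|_{L^p}^p+2\|f\|_{L^{2p}}^p .
 \end{align*}
 Thus for $p\ge2$,
 \begin{equation}\label{cp}
  \|f\circ X^\eps\|_{L^p}\le e^n\big(\|f\|_{L^p}+\|f\|_{L^{2p}}\big).
 \end{equation}
 This yields (\ref{cY}) for $X^\eps$, so that $\|m^\eps\|_Y\le3e^n\delta(t)=\frac1{2e\kappa(t)}$. By Lemma \ref{L21} and (\ref{kap}),
 $I_\eps\le\frac12$. Therefore these estimates persist on all of $[0,\tau]$, and again by Lemma \ref{L21},
 \begin{equation}\label{unif}
  \int_{\{m^\eps(\cdot,\tau)>1\}}e^{13nm^\eps(\cdot,\tau)}\le2 .
 \end{equation}

 By Osgood's lemma, $X^\eps\to X$ and $(X^\eps)^{-1}\to X^{-1}$ uniformly. Hence (\ref{cp}) holds for $X$ if $f$ is continuous with compact support.
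 By monotone approximation it holds for indicator functions of open sets, so that preimages of null sets are null.
 By density it then holds for all $f$, which proves (\ref{cY}). Approximation by continuous functions also shows that
 \begin{equation}\label{conv}
  f^\eps\circ X^\eps\to f\circ X\mbox{ in }L^p\qquad\mbox{whenever }f^\eps\to f\mbox{ in }L^p\cap L^{2p}.
 \end{equation}
 In particular, $L^\eps\to L$ in $L^1((0,\tau);L^2)$. Along a subsequence we thus have $L^\eps(x,\cdot)\to L(x,\cdot)$ in $L^1((0,\tau))$ for a.e.~$x$.
 For these $x$, $F^\eps(x,\cdot)$ converges uniformly to the solution $F$ of $\partial_tF=LF$, $F(0)=I$.
 By (\ref{unif}) and Vitali's theorem, $F^\eps$, $J^\eps$ and $\cof F^\eps$ converge in $L^\infty((0,\tau);L^2_{loc})$.
 It follows that $F=\na X$, and (\ref{cv}) results in the limit, first for continuous compactly supported $f$ and then in general.
 The pointwise bounds follow from the ODE.
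\qed

Since $\delta(t)\to0$ as $t\to0$, large deformations are very rare at small times. From now on we write
\[
 g:=|L_1|+|L_2|\qquad\mbox{and}\qquad m:=m_1+m_2 .
\]

\begin{lem}\label{L32}
 There exists $C>0$ such that for a.e.~$t\in(0,\tau)$, for $i\in\{1,2\}$ and for all measurable $f$,
 \begin{gather}
  \|g\|_Y\le C\alpha(t),\qquad\int m^4e^{6nm}\le C,\qquad\int m^2e^{6nm}\le Ct,\label{m1}\\
  \int|f\circ X_i|^2e^{6nm}\le C\|f\|_{L^2}^2+Ct\|f\|_{L^4}^2 .\label{m2}
 \end{gather}
 Moreover,
 \begin{equation}\label{m3}
  \int_0^\tau\!\!\int\big(g^2+m^2+|U_1|^2+|U_2|^2\big)e^{6nm}<\infty .
 \end{equation}
\end{lem}
\proof
 By (\ref{cY}), $\|g\|_Y\le3e^n\alpha$ and $\|m\|_Y\le\frac1{2e\kappa(t)}$. Since $\kappa(t)\ge c_1t^{-(1-\beta)/2}$, Lemma \ref{L21} shows that
 \begin{equation}\label{rare}
  \int_{\{m>1\}}e^{13nm}\le2e^{13n-\kappa(t)}\le c_2t^2 .
 \end{equation}
 This gives the second bound in (\ref{m1}). Splitting at $m=1$ and using (\ref{cv}), we find that
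 \[
  \int|f\circ X_i|^2e^{6nm}\le e^{7n}\|f\|_{L^2}^2+\|f\|_{L^4}^2\Big(\int_{\{m>1\}}e^{12nm}J_i^{-1}\Big)^\frac12,
 \]
 so that (\ref{m2}) follows from (\ref{rare}). We apply (\ref{m2}) to $f=\na u_i$ and to $f=u_i$. As $t\alpha^2$ is integrable,
 this proves (\ref{m3}) for $g$ and $U_i$. Consequently $\int m^2\le t\int_0^t\int g^2\le c_3t$.
 Together with (\ref{rare}), this yields the last bound in (\ref{m1}) and completes the proof of (\ref{m3}).
\qed

To make the viscous stress pointwise coercive, we let $\mu_0:=\min_{[0,R]}\mu$ and
\[
 \widetilde S(r,M):=S(r,M)-\mu_0\big(M^T-(\tr M)I\big).
\]
Since $\na u^T-(\dv u)I$ is divergence-free, (\ref{w2}) remains true with $\widetilde S$ in place of $S$.
By (\ref{A}) and the inequality $(M+M^T):M\ge\frac2n(\tr M)^2$, for $r\in[0,R]$ we have
\begin{equation}\label{coer}
 \big(\widetilde S(r,M)-\widetilde S(r,0)\big):M
 \ge\mu_0|M|^2+\Big\{\frac2n\big(\mu(r)-\mu_0\big)+\lam(r)+\mu_0\Big\}(\tr M)^2\ge\mu_0|M|^2 .
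\end{equation}
We can now pass to material coordinates. Here $\cof F=(\det F)F^{-T}$.

\begin{lem}\label{L33}
 Let $r_i:=\rho_i\circ X_i$, $\Sigma_i:=\widetilde S(r_i,L_i)\cof F_i$ and $\xi:=X_1-X_2$. Then $r_iJ_i=\rho_0$ a.e.~in $\Om\times(0,\tau)$, and
 \begin{equation}\label{wave}
  \int_0^\tau\!\!\io\rho_0\,\xi_t\cdot\psi_t=\int_0^\tau\!\!\io(\Sigma_1-\Sigma_2):\na\psi
  \qquad\mbox{for all }\psi\in C_0^\infty(\Om\times[0,\tau);\R^n).
 \end{equation}
\end{lem}
\proof
 We again drop $i$ and use the approximations from Lemma \ref{L31}. For small $\eps$, the function
 $\vp^\eps:=\psi\circ(X^\eps)^{-1}$ has compact support in $\Om\times[0,\tau)$. It belongs to $W^{1,2}((0,\tau);C^k)$ for each $k$,
 and is thus admissible in (\ref{w1}) or (\ref{w2}). It satisfies $\vp^\eps(\cdot,0)=\psi(\cdot,0)$ and
 \[
  \vp^\eps_t+(u\cdot\na)\vp^\eps=\psi_t\circ(X^\eps)^{-1}+\big((u-u^\eps)\cdot\na\big)\vp^\eps .
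 \]
 By (\ref{unif}), $\na\vp^\eps$ is bounded in $L^\infty((0,\tau);L^{2n})$. Moreover, $u^\eps\to u$ in $L^2((0,\tau);L^2)$, and
 $\rho u\in L^2((0,\tau);L^{2n/(n-1)})$. Hence the last summand does not contribute in the limit.
 The first summand converges uniformly. The stress term equals
 \[
  \int_0^\tau\!\!\io\big(\widetilde S(\rho,\na u)\circ X^\eps\big)\cof F^\eps:\na\psi ,
 \]
 which tends to $\int_0^\tau\io\Sigma:\na\psi$ by (\ref{conv}) and the convergence of $\cof F^\eps$.
 In view of (\ref{cv}), (\ref{w1}) therefore gives $rJ=\rho_0$, and (\ref{w2}) gives
 \[
  \int_0^\tau\!\!\io\rho_0U\cdot\psi_t+\langle j_0,\psi(\cdot,0)\rangle=\int_0^\tau\!\!\io\Sigma:\na\psi .
 \]
 As $\xi_t=U_1-U_2$, subtraction yields (\ref{wave}).
\qed

\section{A first-order energy functional. Proof of Theorem \ref{T1}}\label{s4}
We compare the two flows by means of
\[
 A:=F_2F_1^{-1},\qquad B:=\cof A,\qquad N:=|A-I|^2+|B-I|^2\qquad\mbox{and}\qquad K:=L_1-L_2 .
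\]
The non-diffusing quantities $A$ and $B$ solve linear ODEs that are forced by $K$.

\begin{lem}\label{L41}
 The function $y(t):=\io J_1N$ is absolutely continuous on $[0,\tau]$. There exists $C>0$ such that
 $N\le Cm^2e^{2nm}$, and such that for a.e.~$t\in(0,\tau)$,
 \begin{equation}\label{y}
  y(t)\le Ct,\qquad\|J_1N\|_{L^2(\Om)}\le C\qquad\mbox{and}\qquad y'(t)\le C\io J_1\big(\sqrt N|K|+gN\big).
 \end{equation}
\end{lem}
\proof
 With $\widehat M:=(\tr M)I-M^T$ we have $\partial_t\cof F_i=\widehat L_i\cof F_i$. Thus $A_t=L_2A-AL_1$ and
 $B_t=\widehat L_2B-B\widehat L_1$. Since $|A|+|B|\le c_1e^{nm}$, integration in time shows that $\sqrt N\le c_2me^{nm}$.
 The first two bounds in (\ref{y}) now follow from (\ref{m1}). Next,
 \[
  A_t=-K+L_2(A-I)-(A-I)L_1,\qquad B_t=-\widehat K+\widehat L_2(B-I)-(B-I)\widehat L_1 ,
 \]
 and $\partial_tJ_1=J_1\tr L_1$. Hence $|\partial_t(J_1N)|\le c_3J_1(\sqrt N|K|+gN)$.
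 The right-hand side is integrable over $\Om\times(0,\tau)$ by (\ref{m1}) and (\ref{m3}), and the claim follows.
\qed

The parabolic part dissipates $K$. It is essential that the error below is quadratic in $\sqrt N$ also where $N$ is large.

\begin{lem}\label{L42}
 After modification on a null set, $t\mapsto\io\rho_0|\xi_t|^2$ is absolutely continuous on $[0,\tau]$ and vanishes at $t=0$.
 There exists $C>0$ such that for a.e.~$t\in(0,\tau)$,
 \begin{equation}\label{kin}
  \frac12\frac d{dt}\io\rho_0|\xi_t|^2+\frac{\mu_0}2\io J_1|K|^2\le C\io J_1(1+g^2)N .
 \end{equation}
\end{lem}
\proof
 Let $S_i:=\widetilde S(r_i,L_i)$. Then
 \[
  \Sigma_1-\Sigma_2=(S_1-S_2B)\cof F_1\qquad\mbox{and}\qquad\na\xi_t=(L_1-L_2A)F_1 .
 \]
 Lemma \ref{L33} shows that $r_1=r_2\det A$. Since $r_i\in[0,R]$, we obtain
 \[
  |r_1-r_2|\le R\min\{1,|\det A-1|\}\le c_1|A-I| .
 \]
 By Lipschitz continuity of $\mu,\lam$ and $P$ on $[0,R]$, it follows that
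 \[
  S_1-S_2B=\widetilde S(r_1,K)-\widetilde S(r_1,0)+Z_1\qquad\mbox{and}\qquad L_1-L_2A=K+Z_2 ,
 \]
 where $|Z_1|+|Z_2|\le c_2(1+g)\sqrt N$. Using (\ref{coer}) and Young's inequality, we infer that
 \begin{equation}\label{pt}
  (\Sigma_1-\Sigma_2):\na\xi_t=J_1(S_1-S_2B):(L_1-L_2A)\ge\frac{\mu_0}2J_1|K|^2-c_3J_1(1+g^2)N .
 \end{equation}
 We also see that $|\Sigma_1-\Sigma_2|+|\na\xi_t|\le c_4(g+m)e^{3nm}$. By (\ref{m3}), therefore, $\Sigma_1-\Sigma_2\in L^2(\Om\times(0,\tau))$ and
 $\xi_t\in L^2((0,\tau);W^{1,2})$. For a.e.~$t$, $\xi_t(\cdot,t)$ is continuous and vanishes outside $\Om$, so that it belongs to $W_0^{1,2}(\Om;\R^n)$.

 We extend $\xi_t$ and $\Sigma_1-\Sigma_2$ by zero to $t<0$, mollify (\ref{wave}) in time, and test by the mollified $\xi_t$.
 As $\rho_0$ is bounded and independent of $t$, in the limit this gives
 \[
  \frac12\io\rho_0|\xi_t(\cdot,t)|^2=-\int_0^t\!\!\io(\Sigma_1-\Sigma_2):\na\xi_t\qquad\mbox{for a.e.~}t\in(0,\tau).
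 \]
 Together with (\ref{pt}), this proves the lemma.
\qed

We now combine the two inequalities with a large weight.

\begin{lem}\label{L43}
 Let $\beta':=\frac{1+\beta}2$. There exists a nonnegative $\phi\in L^1((0,\tau))$ such that for every $\Lambda\ge2$, the function
 \[
  \F(t):=\frac12\io\rho_0|\xi_t|^2+\Lambda t^{-\beta'}y(t),\qquad t\in(0,\tau],
 \]
 satisfies $\F(t)\to0$ as $t\searrow0$, and
 \begin{equation}\label{odi}
  \F'(t)\le\Lambda\phi(t)\big(\F(t)+\Lambda e^{-\Lambda}\big)\qquad\mbox{for a.e.~}t\in(0,\tau).
 \end{equation}
\end{lem}
\proof
 The first claim follows from Lemma \ref{L42} and $y(t)\le Ct$, because $\beta'<1$.
 In what follows, all constants are independent of $\Lambda$. The weight $b(t):=\Lambda t^{-\beta'}$ is decreasing, and $b\ge1$.
 We add (\ref{kin}) to $b$ times the last inequality in (\ref{y}), and use
 \[
  Cb\sqrt N|K|\le\frac{\mu_0}2|K|^2+c_1b^2N\qquad\mbox{and}\qquad bg\le b^2+g^2 .
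 \]
 This gives
 \begin{equation}\label{F1}
  \F'\le c_2b^2y+c_2\io g^2J_1N .
 \end{equation}
 For $p\ge2$, the H\"older inequality, (\ref{m1}) and (\ref{y}) show that
 \[
  \io g^2J_1N\le\|g\|_{L^{2p}}^2\,y^{1-\frac2p}\,\|J_1N\|_{L^2}^\frac2p\le c_3p^2\alpha^2y^{1-\frac2p}\le c_3e^2p^2\alpha^2(y+e^{-p}).
 \]
 In the last step we have distinguished the cases $y\ge e^{-p}$ and $y<e^{-p}$.
 We choose $p:=\Lambda+\ln\frac1t$. Then $e^{-p}=te^{-\Lambda}$ and $p^2\le c_4\Lambda^2t^{\beta-\beta'}$, whence
 \[
  \io g^2J_1N\le c_5\Lambda t^\beta\alpha^2\big(by+\Lambda e^{-\Lambda}\big).
 \]
 Since $by\le\F$, (\ref{F1}) thus implies (\ref{odi}) with $\phi(t):=c_2t^{-\beta'}+c_2c_5t^\beta\alpha^2(t)$.
\qed

\noindent{\sc Proof} of Theorem \ref{T1}. \quad
 We take $\tau'\in(0,\tau)$ such that $\int_0^{\tau'}\phi\le\frac12$. By Lemma \ref{L43} and Gronwall's lemma,
 \[
  \frac12\io\rho_0|\xi_t|^2+y(t)\le\F(t)\le\Lambda e^{-\Lambda/2}\qquad\mbox{for all }t\in(0,\tau')\mbox{ and }\Lambda\ge2 .
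 \]
 The left-hand side does not depend on $\Lambda$, and hence vanishes. Therefore $F_1=F_2$, so that $\xi_t(\cdot,t)$ is spatially constant.
 As $\io\rho_0|\xi_t|^2=0$ and $\rho_0\not\equiv0$, we get $\xi_t=0$. Thus $X_1=X_2$, $U_1=U_2$ and $r_1=r_2$.
 By (\ref{cv}), the two solutions agree on $(0,\tau')$.

 Suppose that the maximal interval on which they agree is $(0,T^*)$ with $T^*<T$. By (\ref{w1}) and (\ref{w2}), $\rho_i$ and $\rho_iu_i$ are
 continuous in time with values in $\mathcal D'(\Om)$. Both pairs are therefore weak solutions on $(T^*,T)$ with the same data at $T^*$,
 and they satisfy (\ref{cl}) with the weight $(t-T^*)^\beta\le t^\beta$.
 On the torus, the density at time $T^*$ is nontrivial by conservation of mass. In all other cases
 nontriviality is not needed, since a constant in $W_0^{1,2}(\Om)$ vanishes.
 The above argument now contradicts the maximality of $T^*$.
\qed

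\noindent{\sc Proof} of Corollary \ref{C2}. \quad
 For a.e.~$t$ we have $\dv S(\rho,\na u)=f$. By Theorem \ref{T1}, it suffices to deduce that
 \begin{equation}\label{Yf}
  \|\na u\|_Y\le C\big(1+\|\na u\|_{L^2}+\|f\|_{L^q}\big).
 \end{equation}
 In case i), the effective flux $E:=(2\mu+\lam(\rho))\dv u-P(\rho)$ and $\curl u:=\na u-\na u^T$ satisfy
 $\Delta E=\dv f$ and $\mu\Delta\curl u=\curl f$. As $q>n$, interior estimates on unit balls bound $E$ and $\curl u$ in $L^\infty$
 by the right-hand side of (\ref{Yf}). Since $2\mu+\lam\ge\mu$, the same holds for $\dv u$. Now (\ref{Yf}) follows from the
 Calder\'on-Zygmund inequality
 \[
  \|\na u\|_{L^p}\le Cp\big(\|\dv u\|_{L^p}+\|\curl u\|_{L^p}\big),\qquad p\ge2 .
 \]
 In case ii), $v:=u-\cG P(\rho)$ solves $\cL v=f$. Thus $\|\na v\|_Y\le C\|\na v\|_{W^{1,n}}\le C\|f\|_{L^n}$, and (\ref{Yf}) follows from
 (\ref{bmo}) or its periodic counterpart.
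\qed

\section{Local existence and a linearly damped low-order energy}\label{s5}
From now on we work in the setting of Theorem \ref{T3}, and we fix $p\in(1,2)$ such that $2-\frac2p>\frac nq$. Then
\begin{equation}\label{trace}
 W_0^{1,q}\hookrightarrow D:=\big(L^q,W^{2,q}\cap W_0^{1,q}\big)_{1-\frac1p,p}\hookrightarrow L^\infty .
\end{equation}
We first consider regular data, by which we mean that
\begin{equation}\label{reg}
 \rho_0\in W^{1,q}(\Om),\qquad\min_{\bom}\rho_0>0,\qquad\io\rho_0=|\Om|\qquad\mbox{and}\qquad u_0\in W_0^{1,q}(\Om;\R^n).
\end{equation}
By \cite{Dan}, for positive $\rho_0\in W^{1,q}$ and $u_0\in D$ there is a unique solution on a maximal interval $[0,\tm)$ such that for all $T<\tm$,
\[
 0<\rho\in C^0([0,T];W^{1,q})\qquad\mbox{and}\qquad u\in\mathbb E_T:=W^{1,p}((0,T);L^q)\cap L^p((0,T);W^{2,q}\cap W_0^{1,q}).
\]
We recall that $\mathbb E_T\hookrightarrow C^0([0,T];D)$. Our basic substitution is
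\[
 \sig:=P(\rho)-P(1),\qquad G:=\cG\sig,\qquad v:=u-G,\qquad h:=\cH\sig .
\]
It turns (\ref{0}) into
\begin{gather}
 v_t-\cL v=(1-\rho)v_t-\rho G_t-\rho(u\cdot\na)u,\label{v}\\
 \sig_t+u\cdot\na\sig=-\rho P'(\rho)\dv u,\qquad\nu\dv u=\nu\dv v+\sig+h .\label{s}
\end{gather}
Since $\sig_t=-\dv(\sig u)+(\sig-\rho P'(\rho))\dv u$, (\ref{ell}) and the Poincar\'e inequality show that
\begin{equation}\label{Gt}
 \|G_t\|_{L^q}\le C\|\na u\|_{L^q}\qquad\mbox{as long as }\tfrac12\le\rho\le2 .
\end{equation}
As in \cite{SWZ}, a logarithmic inequality provides an extensibility criterion that involves no derivatives of $\rho$.

\begin{lem}\label{L51}
 If $\frac12\le\rho\le2$ in $\Om\times(0,\tm)$ and $\sup_{T<\tm}\|v\|_{\mathbb E_T}<\infty$, then $\tm=\infty$.
\end{lem}
\proof
 For $f\in W^{1,q}(\Om)$, comparison with the mean over $\Om\cap B_\varrho(x)$ gives
 $|f(x)|\le c_1k\varrho^{-n/k}\|f\|_Y+c_1\varrho^\theta\|f\|_{W^{1,q}}$ for $\varrho\in(0,1)$ and $k\ge2$.
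 We apply this to $f=\na G$, with $\varrho:=(e+\|\na\rho\|_{L^q})^{-1/\theta}$ and $k:=2+\ln\frac1\varrho$. By (\ref{ell}) and (\ref{bmo}),
 $z:=\ln(e+\|\na\rho\|_{L^q})$ then satisfies $\|\na G\|_{L^\infty}\le c_2z$. The continuity equation yields
 \[
  \frac d{dt}\|\na\rho\|_{L^q}\le c_3\|\na u\|_{L^\infty}\|\na\rho\|_{L^q}+c_3\|u\|_{W^{2,q}},
 \]
 and hence $z'\le c_4(z+\|v\|_{W^{2,q}})$. If $\tm$ were finite, $z$ would thus be bounded. By (\ref{ell}) and (\ref{Gt}),
 $u$ would belong to $\mathbb E_{\tm}$. Then $(\rho,u)$ would converge in $W^{1,q}\times D$ as $t\nearrow\tm$, and the solution could be extended.
\qed

We fix $\delta_0\in(0,\frac12]$ such that $P'\ge\frac12P'(1)$ on $[1-\delta_0,1+\delta_0]$, and we abbreviate
\[
 \eta_0:=\|\rho_0-1\|_\star+\|u_0\|_{W^{1,q}} .
\]
The following estimates are conditional: they assume that for some $\delta\in(0,\delta_0]$ and $T\in(0,\tm)$,
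\begin{equation}\label{hyp}
 \|\rho-1\|_\star\le\delta\quad\mbox{and}\quad\|u\|_{L^\infty}\le1\quad\mbox{on }[0,T],\qquad\mbox{and}\qquad\int_0^T\|u/d\|_{L^\infty}\le1 .
\end{equation}
Under (\ref{hyp}), $\|\sig\|_\star$ and $\|\rho-1\|_\star$ are comparable. All constants below are independent of $T$, of $\delta$ and of the data.
The decay of the physical energy is obtained by a known argument (cf.~\cite{FZZ}).

\begin{lem}\label{L52}
 There exist $\omega_0>0$ and $C>0$ such that (\ref{reg}) and (\ref{hyp}) imply
 \[
  \|u\|_{L^2}+\|v\|_{L^2}+\|\sig\|_{L^2}\le C\eta_0e^{-\omega_0t}\qquad\mbox{for all }t\in[0,T].
 \]
\end{lem}
\proof
 Let $\Pi''(r)=P'(r)/r$ with $\Pi(1)=\Pi'(1)=0$, so that $\Pi(\rho)$ is comparable to $(\rho-1)^2$. Then
 \[
  \frac d{dt}\io\Big\{\frac12\rho|u|^2+\Pi(\rho)\Big\}\le-\mu\io|\na u|^2 .
 \]
 Let $\cB$ be the Bogovskii operator (\cite{Gal}). It satisfies $\dv\cB f=f$ and $\|\cB f\|_{W_0^{1,2}}\le c_1\|f\|_{L^2}$ if $\io f=0$,
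 and $\|\cB\dv w\|_{L^2}\le c_1\|w\|_{L^2}$ for $w\in W_0^{1,2}$. Using (\ref{hyp}) and the Poincar\'e inequality, we obtain
 \begin{align*}
  \frac d{dt}\io\rho u\cdot\cB(\rho-1)&=\io\big(\rho u\otimes u-S(\rho,\na u)\big):\na\cB(\rho-1)-\io\rho u\cdot\cB\dv(\rho u)\\
  &\ge c_2\io(\rho-1)^2-c_3\io|\na u|^2 .
 \end{align*}
 For small fixed $\eps>0$, the functional $\F_1:=\io\{\frac12\rho|u|^2+\Pi(\rho)-\eps\rho u\cdot\cB(\rho-1)\}$ is therefore comparable to
 $\|u\|_{L^2}^2+\|\sig\|_{L^2}^2$ and satisfies $\F_1'+c_4\F_1\le0$. Finally, $\|G\|_{L^2}\le c_5\|\sig\|_{L^2}$.
\qed

\section{Estimates for the parabolic and the damped components}\label{s6}
The Dirichlet realization of $\cL$ has maximal $L^p$-$L^q$ regularity on $(0,\infty)$ (see \cite{Dan}). By perturbation, there is $\omega_2>0$
such that the same holds for $\cL+\omega$ whenever $0\le\omega\le\omega_2$. We fix
\[
 \omega:=\frac12\min\{\omega_0,\ a\omega_1,\ \omega_2,\ a\},\qquad\mbox{where }a:=\frac{P'(1)}\nu .
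\]
For a normed space $Z$ we write $[f]_Z:=\|e^{\omega t}f\|_{L^p((0,T);Z)}$, and we set
\[
 M_v:=[v_t]_{L^q}+[v]_{W^{2,q}}+\sup_{t\le T}e^{\omega t}\|v\|_{L^\infty},\qquad
 M_\sig:=[\sig]_\star+\sup_{t\le T}e^{\omega t}\|\sig\|_\star .
\]
In the parabolic equation, $\sig$ enters only through terms of lower order.

\begin{lem}\label{L61}
 There exists $\delta_1\in(0,\delta_0]$ such that for each $\eps\in(0,1)$ one can find $C(\eps)>0$ with the following property.
 If (\ref{reg}) and (\ref{hyp}) hold with $\delta\le\delta_1$, then $M_v\le\eps M_\sig+C(\eps)\eta_0$.
\end{lem}
\proof
 By (\ref{ell}), $\|v(\cdot,0)\|_{W^{1,q}}\le c_1\eta_0$. We apply maximal regularity to (\ref{v}). Using (\ref{trace}), (\ref{Gt}) and (\ref{hyp}), we get
 \[
  M_v\le c_2\big(\eta_0+\delta M_v+[\na u]_{L^q}\big).
 \]
 For each $\eps'>0$, (\ref{ell}) and interpolation give
 \[
  \|\na u\|_{L^q}\le\|\na v\|_{L^q}+c_3\|\sig\|_{L^q}\le\eps'\big(\|v\|_{W^{2,q}}+\|\sig\|_\star\big)+c_4(\eps')\big(\|v\|_{L^2}+\|\sig\|_{L^2}\big).
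 \]
 As $\omega<\omega_0$, Lemma \ref{L52} thus shows that $[\na u]_{L^q}\le\eps'(M_v+M_\sig)+c_5(\eps')\eta_0$.
 It remains to require $c_2\delta_1\le\frac14$ and to take $\eps':=\frac\eps{4c_2}$.
\qed

The main step is to recover damping in (\ref{s}) in spite of the presence of $h$.

\begin{lem}\label{L62}
 There exist $\delta_2\in(0,\delta_0]$ and $\Gamma_1>0$ such that if (\ref{reg}) and (\ref{hyp}) hold with $\delta\le\delta_2$, then
 $M_\sig\le\Gamma_1(\eta_0+M_v)$.
\end{lem}
\proof
 By (\ref{s}), (\ref{H1}) and the embedding $W^{2,q}\hookrightarrow C^{1+\theta}(\bom)$,
 \begin{equation}\label{ud}
  \|\dv u\|_\star+\|u/d\|_{L^\infty}\le c_1\big(\|v\|_{W^{2,q}}+\|\sig\|_\star\big).
 \end{equation}
 We rewrite (\ref{s}) as
 \begin{equation}\label{s2}
  \sig_t+u\cdot\na\sig+a\sig=-ah+Q,\qquad Q:=-P'(1)\dv v-\big(\rho P'(\rho)-P'(1)\big)\dv u .
 \end{equation}
 Let $z:=\|v\|_{W^{2,q}}+\delta\|\sig\|_\star$. Then (\ref{hyp}), (\ref{ud}) and Lemma \ref{L22} show that
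 \begin{equation}\label{Q}
  \|Q\|_\star+\|\cH(Q-u\cdot\na\sig)\|_{C^\theta}\le c_2z .
 \end{equation}
 We now apply $\cH$ to (\ref{s2}). Since $\cH\sig+\cH h=\cK h$, this gives
 \[
  h_t+a\cK h=\cH(Q-u\cdot\na\sig).
 \]
 The mean-free part of $h$ can be estimated by Duhamel's formula, Lemma \ref{L23}, (\ref{H1}) and (\ref{Q}).
 Its mean is controlled by Lemma \ref{L52}, because $\io h=-\io\sig$. Hence
 \[
  \|h(\cdot,t)\|_{C^\theta}\le c_3\eta_0e^{-2\omega t}+c_3\int_0^te^{-2\omega(t-s)}z(s)\,ds ,
 \]
 and by Young's convolution inequality,
 \begin{equation}\label{hb}
  [h]_{C^\theta}\le c_4\big(\eta_0+[z]_\R\big).
 \end{equation}

 Next, let $x(\cdot)$ be a trajectory of $u\in L^1((0,T);W^{1,\infty})$, and let $y\in\pO$. The point $y$ is at rest, and
 $|u(x(t),t)|\le\|u/d\|_{L^\infty}|x(t)-y|$. By (\ref{hyp}), therefore,
 \[
  |x(s)-y|\le e\,|x(t)-y|\qquad\mbox{for all }s,t\in[0,T].
 \]
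 We apply the variation-of-constants formula for (\ref{s2}) to $\sig(x(t),t)$ and to $\sig(x(t),t)-\sig(y,t)$. In view of (\ref{Q}), this yields
 \[
  \|\sig(\cdot,t)\|_\star\le c_5\eta_0e^{-at}+c_5\int_0^te^{-a(t-s)}\big(\|h(\cdot,s)\|_{C^\theta}+z(s)\big)ds .
 \]
 Since $a\ge2\omega$, together with (\ref{hb}) this gives
 \[
  M_\sig\le c_6\big(\eta_0+[z]_\R\big)\le c_6\big(\eta_0+M_v+\delta M_\sig\big).
 \]
 The claim follows if $c_6\delta_2\le\frac12$.
\qed

\section{Closing the loop. Proof of Theorem \ref{T3}}\label{s7}
For small regular data, the hypothesis (\ref{hyp}) improves itself.

\begin{lem}\label{L71}
 There exist $\eta_1>0$ and $\Gamma_2>0$ such that if (\ref{reg}) holds with $\eta_0\le\eta_1$, then $\tm=\infty$, and for all $T>0$
 we have (\ref{hyp}) with $\delta=\delta_0$ as well as $M_v+M_\sig\le\Gamma_2\eta_0$.
\end{lem}
\proof
 Let $\delta:=\min\{\delta_1,\delta_2\}$. If $\eta_1$ is small, then by continuity (\ref{hyp}) holds for small $T$.
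 Whenever it holds, Lemma \ref{L62} and Lemma \ref{L61} with $\eps:=\frac1{2(1+\Gamma_1)}$ give $M_v+M_\sig\le\Gamma_2\eta_0$.
 By (\ref{ell}), (\ref{ud}) and the H\"older inequality, this implies that
 \[
  \sup_{t\le T}e^{\omega t}\big(\|\rho-1\|_\star+\|u\|_{L^\infty}\big)+\int_0^T\|u/d\|_{L^\infty}\le c_1\eta_0 .
 \]
 If $c_1\eta_1\le\frac\delta2$, then all inequalities in (\ref{hyp}) are strict. By continuity, (\ref{hyp}) thus holds for every $T<\tm$,
 and Lemma \ref{L51} shows that $\tm=\infty$.
\qed

These bounds involve no interior regularity of $\rho$, and so they survive approximation.
For the compactness of the density we use the effective flux argument of Lions (\cite{Lions}).

\medskip
\noindent{\sc Proof} of Theorem \ref{T3}. \quad
 We choose $\vp_k\in C^1(\bom)$ and $\psi_k\in C_0^\infty(\Om)$ such that $\vp_k\to\vp_0$ and $\psi_k\to\psi_0$ a.e., with
 $\|\vp_k\|_{C^\theta}\le c_1\eta$ and $\|\psi_k\|_{L^\infty}\le\eta$. We let $\rho_{0k}:=1+\vp_k+d^\theta\psi_k+\gamma_k$, where the constants
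 $\gamma_k\to0$ are such that $\io\rho_{0k}=|\Om|$. Then $\|\rho_{0k}-1\|_\star\le c_2\eta$.
 For small $\eta$, Lemma \ref{L71} therefore provides global solutions $(\rho_k,u_k)$ with data $(\rho_{0k},u_0)$,
 and these satisfy (\ref{dec}) uniformly in $k$.

 Fix $T>0$. With $\vartheta:=(2-\frac nq)^{-1}$, the Gagliardo-Nirenberg inequality gives
 $\|\na v_k\|_{L^\infty}\le c_3\|v_k\|_{W^{2,q}}^\vartheta\|v_k\|_{L^\infty}^{1-\vartheta}$, and $2\vartheta<p$ by our choice of $p$.
 In view of (\ref{bmo}), it follows that
 \begin{equation}\label{Yk}
  \sup_k\int_0^T\|\na u_k\|_Y^2\,dt<\infty .
 \end{equation}
 By (\ref{Gt}), $\partial_tu_k$ is bounded in $L^p((0,T);L^q)$, and $\partial_t\rho_k$ is bounded in $L^\infty((0,T);W^{-1,2})$.
 Along a subsequence, which we may choose independently of $T$, we thus have $u_k\to u$ strongly in $L^2(\Om\times(0,T))$ and
 weakly in $L^2((0,T);W_0^{1,2})$. Moreover, $\rho_k\to\rho$ weakly-$*$ in $L^\infty(\Om\times(0,T))$ and strongly in $C^0([0,T];(C^\theta(\bom))^*)$,
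 because $L^\infty(\Om)$ embeds compactly into $(C^\theta(\bom))^*$. In particular, (\ref{w1}) holds.

 By (\ref{s}) and (\ref{H1}), $\nu\dv u_k-\sig_k=\nu\dv v_k+h_k$ is bounded in $L^p((0,T);C^\theta(\bom))$. Hence, as $k\to\infty$,
 \begin{equation}\label{flux}
  \nu\int_0^T\!\!\io(\rho_k\dv u_k-\rho\dv u)=\int_0^T\!\!\io(\rho_k-\rho)\big(P(\rho_k)-P(\rho)\big)+o(1).
 \end{equation}
 Both $\rho_k$ and $\rho$ are renormalized solutions of their continuity equations (\cite{DL}). The left-hand side of (\ref{flux}) therefore equals
 \[
  \nu\io\big(\rho_{0k}\ln\rho_{0k}-\rho_0\ln\rho_0\big)-\nu\io\big(\rho_k\ln\rho_k-\rho\ln\rho\big)(\cdot,T).
 \]
 By convexity, the upper limit of this expression is nonpositive. Since $P'\ge\frac12P'(1)$ on the range of the densities, (\ref{flux}) shows that
 $\rho_k\to\rho$ in $L^2(\Om\times(0,T))$. Consequently, (\ref{w2}) holds as well.
 By lower semicontinuity, $(\rho,u)$ inherits (\ref{dec}) and (\ref{Yk}), and thus satisfies (\ref{cl}) with $\beta=0$.
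 Uniqueness follows from Theorem \ref{T1}.
\qed

\end{document}
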